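\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ol}{\overline}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
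\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSpin}{GSpin}

\begin{document}
\title[Finiteness of the Tate--Shafarevich group for $K_2$]{Finiteness of the Tate--Shafarevich group associated to $K_2$ of an elliptic curve over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This article concerns the motive $h^1(E)(2)$ of an elliptic curve $E$ over $\Q$, which governs the non-critical value $L(E,2)$ and the group $K_2(E)$. The regulators of the known elements of $K_2(E)$ are well understood. When $E$ has complex multiplication, Bannai and Kings \cite{BK} proved the $p$-adic Beilinson conjecture at ordinary primes, assuming that the $p$-adic regulator is injective, and Sano and Venjakob \cite{SV} have recently obtained further results of this kind.

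The conjecture of Bloch and Kato \cite{BlK} requires in addition the \emph{finiteness} of a Selmer group, and much less is known about this. For curves with complex multiplication, Soul\'e \cite{Sou} and Wingberg \cite{Wi} treated regular primes, and for other primes finiteness is a hypothesis in the theorem of Kings \cite{Ki}. For a fixed prime $p$, Kato's Euler system \cite{Kato} gives the corresponding finiteness of $H^2$ for all but finitely many Tate twists. At a given non-critical twist it applies only if the \'etale class of Beilinson's element is known to be non-zero.

Our main theorem (Theorem \ref{thm: main}) proves this finiteness (Conjecture \ref{conj}) for every elliptic curve over $\Q$ and for all primes at once. The Selmer group of $H^1(E_{\ol\Q},\Q_p/\Z_p)$ is finite for \emph{every} $p$ and is zero for \emph{almost all} $p$. Hence the whole Tate--Shafarevich group of $h^1(E)(2)$ is finite, and its Selmer rank is the order of vanishing of $L(E,s)$ at $s=0$. For curves over $\Q$ with complex multiplication, the theorem of Kings for $K_2$ becomes unconditional, including the injectivity of the global $p$-adic regulator on Deninger's elements. We do not prove that this regulator remains non-zero after localization at $p$, nor that $K_2(E)$ has finite rank.

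The proof pairs two Euler systems with each other. A Heegner point and an elliptic unit define a symbol in $K_1(E)$. We show that such symbols are the Fourier coefficients of a Siegel modular form of Saito--Kurokawa type, which forces certain combinations of them to be torsion. We control this torsion uniformly in $p$. A Kolyvagin derivative \cite{Ko} of such a combination is a torsion element ramified at one auxiliary prime, and it bounds the Selmer group by duality, in the manner of Flach \cite{Fl2}. The idea that symbols of special elements should be governed by automorphic forms of Eisenstein type is due to Sharifi \cite{Sh}. The generating series is modelled on that of Kudla \cite{Ku}.

\section{The Bloch--Kato conjecture}

Let $E$ be an elliptic curve over $\Q$ of conductor $N$. For a prime $p$, we let $T=T_pE$ and $V=T\otimes\Q_p$, and we put
$$
T^*=\Hom(T,\Z_p)=H^1(E_{\ol\Q},\Z_p),\qquad V^*=T^*\otimes\Q_p,\qquad A_p=V^*/T^*.
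$$
The realization of $h^1(E)(2)$ is $V(1)$, and $V^*$ is its Tate dual. The Selmer group $H^1_f(\Q,A_p)$ consists of the classes which at every place $v$ lie in the image of $H^1_f(\Q_v,V^*)$.

Let $\Sigma$ be the set of primes of split multiplicative reduction. For $v\in\Sigma$, Tate's uniformization gives a surjection $j_v:T\to\Z_p$ of $\Gal(\ol\Q_v/\Q_v)$-modules. We denote its transpose by $\iota_v:\Z_p\to T^*$.

\begin{lemma}\label{lem: local}
We have $H^1_f(\Q_v,V^*)=0$ for $v\notin\Sigma$, and $H^1_f(\Q_v,V^*)=\iota_vH^1_{\mathrm{ur}}(\Q_v,\Q_p)$ for $v\in\Sigma$.
\end{lemma}

\begin{proof}
The tangent space of $V^*$ is zero. So for every finite $v$, including $v=p$, the dimension of $H^1_f(\Q_v,V^*)$ is that of $H^0(\Q_v,V^*)$. This is one if $v\in\Sigma$ and zero otherwise. For $v\in\Sigma$, the map $\iota_v$ is injective on $H^1$ because its cokernel $\Q_p(-1)$ has no invariants.
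\end{proof}

The conjectures of \cite[\S5]{BlK} predict the following.

\begin{conjecture}\label{conj}
The group $\bigoplus_pH^1_f(\Q,A_p)$ is finite.
\end{conjecture}

We recall three consequences of global duality. First, the Tate--Shafarevich group $\Sha(h^1(E)(2))$ is the sum over $p$ of the quotients of $H^1_f(\Q,E[p^\infty](1))$ by their maximal divisible subgroups. By \cite{Fl1}, its $p$-part is dual to the corresponding quotient of $H^1_f(\Q,A_p)$. Second, the Euler characteristic formula gives
\begin{equation}\label{eq: rank}
\dim H^1_f(\Q,V(1))=1+\dim H^1_f(\Q,V^*).
\end{equation}
Third, if $H^1_f(\Q,V^*)=0$ and $S$ is a finite set of primes containing those dividing $pN$, then
\begin{equation}\label{eq: H2}
H^2(\Z[1/S],V(1))\cong\bigoplus_{v\in S}H^2(\Q_v,V(1))\cong\Q_p^{\Sigma}.
\end{equation}

\section{Construction of the special symbols}

Our symbols lie in a variant of Bloch's group $\ker(SK_1(E)\to\Q^\times)$ which keeps track of the primes in $\Sigma$.

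For $v\in\Sigma$, let $\cK_v$ be the completion of $\Q_v(t)$ for the Gauss norm. Tate's uniformization embeds $\Q_v(E)$ into $\cK_v$. The Gauss valuation, followed by the order at $t=0$ on the residue field $\F_v(t)$, gives a valuation $\nu_v$ of rank two on $\Q(E)$. Its centre on the minimal Weierstrass model is the node of the fibre at $v$. We let $\delta_v:K_2(\cK_v)\to\Z$ be the composite of the two corresponding residue maps.

\begin{definition}
We let $W$ be the cokernel of the tame symbol
$$
\partial:\{\beta\in K_2(\Q(E)) : \delta_v(\beta)=0\text{ for all }v\in\Sigma\}\longrightarrow\bigoplus_{P\ne0}k(P)^\times,
$$
where $P$ runs over the closed points of $E$ other than the origin. For a number field $F$, a point $P\in E(F)$ and $u\in F^\times$, we let $\{P,u\}_F\in W$ be the class of $\Nm_{F/k(P)}u$ placed at $P$. If $P=0$, we let $\{P,u\}_F=0$.
\end{definition}

Residue maps commute with norms. This gives the following form of Weil reciprocity (compare \cite{So}).

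\begin{lemma}\label{lem: Weil}
Let $f:C\to E$ be a finite morphism from an irreducible smooth projective curve over $\Q$. Let $g\in\Q(C)^\times$ be a unit for every extension of every $\nu_v$, $v\in\Sigma$. Then for any $\Psi\in\Q(C)^\times$, we have
$\sum_{y\in C}\{f(y),\partial_y\{\Psi,g\}\}_{k(y)}=0$ in $W$.
\end{lemma}

\begin{proof}
The sum is the tame symbol of the norm of $\{\Psi,g\}$ to $K_2(\Q(E))$. The value of $\delta_v$ on this norm is a combination of the double residues of $\{\Psi,g\}$ at the extensions of $\nu_v$, and these vanish.
\end{proof}

Take $C=E_F$ and $g$ constant. We see that if $u\in F^\times$ is a unit above $\Sigma$, then $\{P,u\}_F$ is additive in $P$, and $\{P',u\}_{F'}=\{\Tr_{F'/F}P',u\}_F$ for a finite extension $F'/F$ and $P'\in E(F')$. We also have $\{P,u'\}_{F'}=\{P,\Nm_{F'/F}u'\}_F$ by definition.

We next pass to continuous \'etale cohomology \cite{Ja}. The origin of $E$ gives a decomposition
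\begin{multline}\label{eq: split}
R\Gamma(E,\Z_p(2))=R\Gamma(\Q,\Z_p(2))\\ \oplus R\Gamma(\Q,T(1))[-1]\oplus R\Gamma(\Q,\Z_p(1))[-2],
\end{multline}
whose last summand is the image of the Gysin map from the origin. The Gysin map $\bigoplus_Pk(P)^\times\to H^3(E,\Z_p(2))$ kills tame symbols, so its middle component defines a homomorphism $h:W\to H^2(\Q,T(1))$. Up to sign, $h\{P,u\}_F$ is the corestriction of the cup product $\kappa(P)\cup\kappa(u)$ of the Kummer classes.

For $v\nmid pN$ we have $H^2(\Q_v,T(1))\cong H^1(\F_v,T)\cong E(\F_v)\otimes\Z_p$. We denote the local component of $h$ by $\partial_v$, with the sign chosen so that
\begin{equation}\label{eq: residue}
\partial_v\{P,u\}_F=\sum_{w\mid v}\ord_w(u)\Tr_{k(w)/\F_v}(P\bmod w).
\end{equation}

\begin{proposition}\label{pro: class}
Let $n$ be a power of $p$, and let $\xi\in W$ satisfy $n\xi=0$. Then there exists $\cl(\xi)\in H^1(\Q,E[n](1))$ with the following properties.
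\begin{enumerate}
\item For $v\nmid pN$, its residue in $H^0(\F_v,E[n])$ is $\pm\partial_v\xi$.
\item For $v\in\Sigma$, the valuation of $j_v\cl(\xi)\in H^1(\Q_v,\mu_n)=\Q_v^\times/\Q_v^{\times n}$ is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a representative of $\xi$, and give it the component at the origin which makes its total norm to $\Q^\times$ trivial. By Weil reciprocity, we have $n\xi=\partial\beta$ at all points of $E$, for some $\beta$ killed by all $\delta_v$. Choose a dense open $U\subset E$ which avoids the support of $\xi$ and on which $\beta$ is a sum of symbols of units.

The class of $\beta$ in $H^2(U,\Z_p(2))$ has boundary $\pm n\xi$. It is therefore represented by the restriction of a cochain $b$ on $E$ with $db=\pm n\tilde\xi$, where $\tilde\xi$ is a cocycle supported on $E\setminus U$ representing $\xi$. The reduction of $b$ is a class in $H^2(E,\Z/n(2))$, and we let $\cl(\xi)$ be its middle component for \eqref{eq: split}. Its image under the connecting map to $H^2(\Q,T(1))$ is $\pm h(\xi)$. The connecting map $H^0(\F_v,E[n])\to H^1(\F_v,T)$ is, up to sign, the inclusion of $E(\F_v)[n]$ into $E(\F_v)\otimes\Z_p$. This proves (1).

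Let $v\in\Sigma$. For $f\in(\cK_v\ol\Q_v)^\times$, let $s(f)\in\Z$ be the order at $t=0$ of the reduction of $f/a$, where $a$ is a constant with the same norm as $f$. The Hochschild--Serre edge map followed by $s$ gives a homomorphism
$$
s_*:\ker\bigl(H^2(\cK_v,\Z/n(2))\to H^2(\cK_v\ol\Q_v,\Z/n(2))\bigr)\longrightarrow H^1(\Q_v,\mu_n).
$$
By Tsen's theorem, it is defined on all classes coming from $\Q_v(E)$ or from $\Q_v(t)$.

The restriction of $s$ to $E[n]=H^1(E_{\ol\Q_v},\mu_n)$ is $\pm j_v$. Indeed, if $P$ is represented by $a$ with $a^n=q_E^i$, where $q_E$ is the Tate period, then a function with divisor $n(P)-n(0)$ is $t^{\pm i}$ times the $n$-th power of a quotient of theta functions. The outer summands of \eqref{eq: split} do not contribute to $s_*$. Hence $j_v\cl(\xi)=\pm s_*(\beta)$.

It remains to show that $\ord_vs_*(\beta)\equiv\pm\delta_v(\beta)$ modulo $n$. Since $\Q_v(t)$ is dense in $\cK_v$ and $\cK_v^{\times n}$ is open, we may replace $\beta$ by an element of $K_2(\Q_v(t))$. For a rational function, $s$ is the degree of the part of its divisor in the open unit disc. Thus $s_*(\beta)^{\pm1}$ is the product of the norms of the tame symbols $\partial_y\beta$ over the closed points $y$ of this disc. The required congruence is now the statement that the Gersten sequence of the local ring $\Z_v[t]_{(v,t)}$ is a complex.
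\end{proof}

We now construct elements of $W$. Fix a prime $N_0\nmid N$ and let $M=NN_0$. By modularity \cite{BCDT} and the Manin--Drinfeld theorem, there is a non-constant morphism $\pi:X_0(M)\to E$ which sends every cusp to $0$. We let
$$
g=\Delta(\tau)/\Delta(N_0\tau)\in\cO(Y_0(M))^\times.
$$
Both $g$ and $g^{-1}$ are integral over $\Z[1/N_0][j]$, so the CM values of $g$ are units outside $N_0$. For a prime $\ell\nmid M$, with $a_\ell=\ell+1-\#E(\F_\ell)$, we have
\begin{equation}\label{eq: Hecke}
\pi(T_\ell P)=a_\ell\,\pi(P),\qquad g(T_\ell P)=g(P)^{\ell+1}.
\end{equation}

Let $X$ be the surface over $\Q$ which classifies pairs of elliptic curves $E_1,E_2$ with full level $M$ structures $\alpha_1,\alpha_2$ having the same Weil pairing. The first basis vectors define a map $y\mapsto(y_1,y_2)$ from $X$ to $Y_0(M)^2$. For a closed point $y$ of $X$, we let
$$
z(y)=\{\pi(y_1),g(y_2)\}_{k(y)},
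$$
and we extend $z$ linearly to zero-cycles.

Put $B=M_2(\Z/M)$. A homomorphism $\phi:E_1\to E_2$ has a class $[\phi]=\alpha_2^{-1}\phi\alpha_1\in B$. For $m\in\frac1M\Z_{>0}$ and $\mu\in B$, let $Z(m,\mu)\to X$ be the smooth curve which classifies the $\phi$ with $\deg\phi=Mm$ and $[\phi]=\mu$.

\begin{lemma}\label{lem: Pic}
The map $z$ induces a homomorphism $\Pic Z(m,\mu)\to W$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem: Weil} to the compactification of a component, with the morphism $\pi(y_1)$ and the function $g(y_2)$. The cusps do not contribute, since they map to $0$.

Suppose that $g(y_2)$ is not a unit for an extension $\nu$ of $\nu_v$. Then $j(E_2)$ is not $\nu$-integral, and by the modular equation neither is $j(E_1)$. So the centre of $\nu$ on the first copy of $X_0(M)_{\Z_{(v)}}$ is the reduction of a cusp. As $v$ exactly divides $M$, this is a smooth point \cite[VI.6.9]{DR}. By the N\'eron property, $\pi$ extends to this point and maps it to the origin. This is impossible, because $\nu_v$ is centred at the node.
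\end{proof}

\begin{definition}
Let $Q=[a,b,m]$ denote the form $ax_1^2+bx_1x_2+mx_2^2$, and let $\mu=(\mu_1,\mu_2)\in B^2$. If $Q$ is positive definite, let $Z(Q,\mu)$ be the finite $\Q$-scheme over $X$ which classifies the pairs $(\phi_1,\phi_2)$ with
$$
\deg(x_1\phi_1+x_2\phi_2)=MQ(x_1,x_2),\qquad[\phi_i]=\mu_i.
$$
We define the \emph{special symbol} $z(Q,\mu)$ to be $z(Z(Q,\mu))$. For other $Q$ we let $z(Q,\mu)=0$. We denote by $\cZ\subset W$ the subgroup generated by the special symbols, and by $\cT$ the torsion subgroup of $\cZ$.
\end{definition}

The element $z(Q,\mu)$ is invariant under the simultaneous action of $\GL_2(\Z)$ on $Q$ and $\mu$. So we may also write $z(\fc,\mu)$ for a positive definite lattice $\fc$ of rank two and a homomorphism $\mu:\fc\to B$.

\section{Special symbols and Siegel modular forms}

Let $L$ be the lattice $M\cdot M_2(\Z)$ with the quadratic form $\det/M$. It is even, of signature $(2,2)$ and level $M$, and $L^\vee/L=B$. The surface $X$ is the Shimura variety of level $M$ for $\GSpin(L_\Q)=\GL_2\times_{\det}\GL_2$, and $Z(m,\mu)$ and $Z(Q,\mu)$ are the special cycles of \cite{Ku}.

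Let $\rho$ be the Weil representation of $\Sp_4(\Z)$ on $\C[B^2]=\bigoplus_\mu\C\fe_\mu$. Fix $m>0$ and $\mu_2$. By a \emph{Jacobi form} of weight $k$ and index $(m,\mu_2)$ we mean a holomorphic function
$$
f(\tau,w)=\sum_{\mu_1}\sum_{b^2\le4am}A(a,b,\mu_1)\,q^a\zeta^b\,\fe_{(\mu_1,\mu_2)},\qquad q=e(\tau),\ \zeta=e(w),
$$
such that $f(\tau,w)e(m\tau')$ transforms with weight $k$ and type $\rho$ under the Jacobi subgroup of $\Sp_4(\Z)$. Here $e(\cdot)$ is the usual exponential of period one.

The next proposition is an integral version of the argument of Borcherds \cite{Bo2} and Yuan--Zhang--Zhang \cite{YZZ}. What matters is that the denominators do not depend on $m$.

\begin{proposition}\label{pro: Jacobi}
Let $\Lambda$ be a positive definite even unimodular lattice which contains a root. Let $\theta_\Lambda$ be its theta series, and put $k=2+\frac12\operatorname{rank}\Lambda$. Consider the formal series
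$$
f_{m,\mu_2}=\theta_\Lambda(\tau)\sum_{a,b,\mu_1}z([a,b,m],(\mu_1,\mu_2))\,q^a\zeta^b\,\fe_{(\mu_1,\mu_2)}.
$$
There is a finite-dimensional $\Q$-vector space $J$ of Jacobi forms of weight $k$ and index $(m,\mu_2)$, spanned by forms with integer coefficients, with the following property. Every $\Z$-linear relation among Fourier coefficients which holds on $J$ holds for $f_{m,\mu_2}$ in $\cZ\otimes\Z[1/6]$.
\end{proposition}

\begin{proof}
The curve $Z(m,\mu_2)$ is a finite disjoint union of Shimura curves $C$. Each is attached to a lattice $L_C$ of signature $(1,2)$, the orthogonal complement of a vector $x$ with $(x,x)=2m$. The level group of $C$ fixes $x$ and acts trivially on $L^\vee/L$, so it acts trivially on $L_C^\vee/L_C$. Let $Z_C(d,\gamma)$, for $d>0$ and $\gamma\in L_C^\vee/L_C$, be the special divisors of $C$. By orthogonal projection to $x^\perp$, the part of $Z([a,b,m],\mu)$ on $C$ is
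$$
Z_C\bigl(a-b^2/4m,\ \gamma(b,\mu_1)\bigr).
$$
Here $\gamma(b,\mu_1)$ is the projection of the set of vectors $y$ in the coset $\mu_1$ with $(x,y)=b$, and the divisor is zero if this set is empty.

The same substitution on Fourier coefficients is the theta decomposition. It takes modular forms of weight $k-\frac12$ for the Weil representation of $L_C$ to Jacobi forms of weight $k$. These spaces of modular forms have bases with integer coefficients \cite{McG}. We let $J$ be the $\Q$-span of the images of these bases, for all $C$. By Lemma \ref{lem: Pic}, it suffices to prove the following. If $(c(d,\gamma))_{d\ge0}$ is an integral relation among the coefficients of all these modular forms, then it holds for $\theta_\Lambda\sum_{d>0,\gamma}Z_C(d,\gamma)q^d\fe_\gamma$ in $\Pic(C)\otimes\Z[1/6]$. We may assume that $c(d,\gamma)=c(d,-\gamma)$ and that all $c(d,\gamma)$ are even.

Put $L'=L_C\oplus\Lambda$. Let $X'$ be the Shimura stack over $\Q$ for $\GSpin(L'_\Q)$ whose level is the discriminant kernel. Denote its special divisors by $Z'(d,\gamma)$ and its tautological line bundle by $\omega$. By \cite[Theorem 3.1]{Bo2}, the numbers $c(d,\gamma)$ are the coefficients of $q^{-d}$ in a weakly holomorphic modular form. By \cite[Theorem 13.3]{Bo1}, there is a meromorphic modular form of weight $c(0,0)/2$ with divisor $\frac12\sum_{d>0}c(d,\gamma)Z'(d,\gamma)$, which transforms under the discriminant kernel $\widetilde{\SO}{}^+(L')$ with some character.

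The lattice $L'$ has real Witt index two, contains a root, and has a unimodular summand of rank at least eight. For such a lattice, Kneser's theorem on generation by reflections implies that the abelianization of $\widetilde{\SO}{}^+(L')$ is a finite $2$-group \cite[Theorem 1.3]{GHS}. Hence
\begin{equation}\label{eq: Borcherds}
\sum_{d>0,\gamma}c(d,\gamma)Z'(d,\gamma)=c(0,0)\,\omega
\end{equation}
in $\Pic(X'_\C)\otimes\Z[1/2]$. The stack $X'$ is geometrically connected, since the spinor norm maps the level group onto $\widehat\Z^\times$. Its units are constant by Koecher's principle. By Hilbert's Theorem 90, the relation \eqref{eq: Borcherds} holds in $\Pic(X')\otimes\Z[1/2]$.

We pull it back by the morphism $C\to X'$. The class of $Z'(d,\gamma)$ pulls back to $\sum_{y\in\Lambda}Z_C(d-(y,y)/2,\gamma)$, where $Z_C(0,0)=-\omega$ and the other terms of non-positive index are zero (see \cite[\S3]{YZZ} or \cite[\S6]{HM}). On $C$, the bundle $\omega$ is the product of the Hodge bundles of $E_1$ and $E_2$, so $12\omega=0$. This proves our assertion.
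\end{proof}

\begin{theorem}\label{thm: modular}
For any homomorphism $\lambda:\cZ\to\Q$, the numbers $\lambda(z(Q,\mu))$ are the Fourier coefficients of a Siegel cusp form $F_\lambda$ of genus two, weight two and type $\rho$. The group $\cZ/\cT$ is finitely generated.
\end{theorem}

\begin{proof}
By Proposition \ref{pro: Jacobi}, each Fourier--Jacobi coefficient of the formal series $F_\lambda$ becomes a Jacobi form after multiplication by $\theta_\Lambda$. The theta series of $E_8$ and $D_{24}^+$ are $E_4$ and $E_4^3+384\Delta$, which have no common zero. So the Fourier--Jacobi coefficients are Jacobi forms of weight two. By the theorem of Bruinier and Westerholt-Raum \cite{BR}, a $\GL_2(\Z)$-symmetric formal series of Jacobi forms of type $\rho$ is a Siegel modular form. It is cuspidal because only positive definite $Q$ occur.

The space of such forms is finite-dimensional, and a form with rational coefficients has bounded denominators \cite{Shi}. Hence $\cZ/\cT$ embeds into a lattice.
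\end{proof}

To control $\cT$, we carry out Aoki's induction on the index \cite{Ao} in characteristic $p$. The use of torsion points in the next lemma follows \cite{RR}.

\begin{lemma}\label{lem: Sturm}
Let $p\nmid6M$. Let $f$ be a Jacobi form of weight $6$ and index $(m,\mu_2)$ with integer coefficients, where $m>2$. If $p$ divides $A(a,b,\mu_1)$ whenever $a<m$, then $p$ divides all the coefficients of $f$.
\end{lemma}

\begin{proof}
For $\alpha,\beta\in\Z_{(p)}$, consider the components of $e(m\alpha^2\tau+m\alpha\beta)f(\tau,\alpha\tau+\beta)$. They are modular forms of weight $6$ and level prime to $p$, whose coefficients are cyclotomic integers. An element of $\SL_2(\Z)$ takes each of them to a $\Z[1/M,\zeta_M]$-linear combination of forms of the same kind.

The exponents of $q$ are the numbers $a+b\alpha+m\alpha^2$. Since
$$
A(a,b,\mu_1)=A(a+b+m,b+2m,\mu_1+\mu_2),
$$
we may assume $|\alpha|\le1/2$ in estimating them. A term which is non-zero modulo $p$ has $a\ge m$, so its exponent is at least $(\sqrt a-\sqrt m/2)^2\ge m/4>1/2$. Thus, modulo a prime above $p$, each of our forms has order greater than $6/12$ in $q$ at every cusp. By the valence formula in characteristic $p$, they are all zero.

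Now take $\alpha=0$. For each $a$ and $\mu_1$, the Laurent polynomial $\sum_bA(a,b,\mu_1)Y^{Mb}$ vanishes on $\ol\F_p^\times$. Hence it is zero modulo $p$.
\end{proof}

\begin{theorem}\label{thm: divisible}
For almost all $p$, the group $\cT$ is $p$-divisible.
\end{theorem}

\begin{proof}
We use Proposition \ref{pro: Jacobi} with $\Lambda=E_8$. For each $(m,\mu_2)$, the coefficient functionals on $J$ generate a free abelian group of finite rank, whose dual consists of the forms in $J$ with integer coefficients. Note also that $\theta_\Lambda$ is invertible in $\Z[[q]]$. Let $\cZ_0$ be the subgroup generated by the $z([a,b,m],\mu)$ with $m\le2$. It follows that $\cZ_0\otimes\Z[1/6]$ is a finitely generated $\Z[1/6]$-module.

Let $p\nmid6M$, and suppose that a non-zero $\lambda:\cZ\to\F_p$ vanishes on $\cZ_0$. Choose $(m,\mu_2)$ with $\lambda(f_{m,\mu_2})\ne0$ and $m$ minimal. Then $m>2$. By Proposition \ref{pro: Jacobi}, the series $\lambda(f_{m,\mu_2})$ is the reduction of a form in $J$ with integer coefficients. We have
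$$
z([a,b,m],(\mu_1,\mu_2))=z([m,b,a],(\mu_2,\mu_1)),
$$
so the coefficients of $\lambda(f_{m,\mu_2})$ with $a<m$ vanish by minimality. This contradicts Lemma \ref{lem: Sturm}. Hence $\cZ_0$ surjects onto $\cZ/p\cZ$.

By Theorem \ref{thm: modular}, we have $\cZ\cong\cT\oplus\Z^d$ for some $d$. For almost all $p$, the group $\cZ_0$ has no $p$-torsion. For such $p\nmid6M$ we obtain
$$
d+\dim\cT/p\cT=\dim\cZ/p\cZ\le\operatorname{rank}\cZ_0\le d.\qedhere
$$
\end{proof}

We next produce elements of $\cT$. The following is the property by which Piatetski-Shapiro \cite{PS} characterized the Saito--Kurokawa lifts.

\begin{proposition}\label{pro: genus}
Let $r\equiv1\pmod M$ be a prime. Let $\fc$ and $\fc'$ be lattices in a positive definite rational plane $U$ which agree away from $r$, and suppose that $\fc'_r=\eta\fc_r$ for some $\eta\in\SO(U\otimes\Q_r)$. Then for any $\mu:\fc/M\fc=\fc'/M\fc'\to B$, we have $z(\fc,\mu)-z(\fc',\mu)\in\cT$.
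\end{proposition}

\begin{proof}
We show that every $\lambda:W\to\Q$ kills this difference. Choose a basis of $\fc$, and let $F$ be the $\mu$-component of $F_\lambda$. It is a cusp form of principal level $M$. Let $\Gamma$ be the principal congruence subgroup of level $M$ in $\Sp_4(\Z[1/r])$. By strong approximation, $F$ defines a square-integrable function on $\Gamma\backslash(\Sp_4(\R)\times\Sp_4(\Q_r))$ which is right invariant under $\Sp_4(\Z_r)$.

Let $\Phi$ be a Schwartz function on $M_2(\Q_r)^2$ invariant under $\GSpin(L)(\Z_r)$. Consider the pairs $(\phi_1,\phi_2)$ in $\Hom(E_1,E_2)[1/r]$ with invariants $(Q,\mu)$, and weight each by the value of $\Phi$ on the induced maps of $r$-adic Tate modules. This gives a zero-cycle $Z(Q,\Phi)$ on $X$. Let $\Phi_0$ be the characteristic function of $M_2(\Z_r)^2$, and let $\Sp_4(\Q_r)$ act by the Weil representation. We claim that the $Q$-th Fourier coefficient of the right translate of $F$ by $\gamma\in\Sp_4(\Q_r)$ is
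\begin{equation}\label{eq: coefficient}
\lambda z\bigl(Z(Q,\gamma\Phi_0)\bigr).
\end{equation}
This holds for $\gamma=1$. Both sides are right invariant under $\Sp_4(\Z_r)$, and they transform in the same way under the Siegel parabolic subgroup of $\Gamma$. That subgroup acts transitively on $\Sp_4(\Q_r)/\Sp_4(\Z_r)$ because $r\equiv1\pmod M$, which proves the claim.

By the unramified theta correspondence \cite{Ra}, every spherical Hecke operator of $\Sp_4(\Q_r)$ acts on $\Phi_0$ as a spherical Hecke operator of $\SO(L\otimes\Q_r)$. The corresponding map on Satake parameters is induced by $\SO_4(\C)\subset\SO_5(\C)$. The operators of the orthogonal group act on the cycles in \eqref{eq: coefficient} as polynomials in the correspondences $T_r\times1$ and $1\times T_r$. By \eqref{eq: Hecke}, these correspondences multiply the value of $z$ on a CM cycle by $a_r$ and $r+1$. Write $a_r=\sqrt r(\alpha+\alpha^{-1})$. If $F=0$ there is nothing to prove. Otherwise $F$ is a Hecke eigenfunction at $r$ with Satake parameter
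$$
\{1,\ (\alpha r^{1/2})^{\pm1},\ (\alpha r^{-1/2})^{\pm1}\}.
$$

The representation $\Pi$ of $\Sp_4(\Q_r)$ generated by $F$ is admissible and unitary, and its spherical vectors form a line which generates it. Hence it is irreducible. It is therefore the spherical constituent of the degenerate principal series $I$, induced from the character $\chi\circ\det$ of the Siegel parabolic, where $\chi$ is unramified and $\chi(r)=\alpha$.

Let $Q$ be the form of $\fc$. Since $Q$ is non-degenerate, only the open Bruhat cell contributes to the $Q$-twisted Jacquet module of $I$ (see \cite{KR}). This module is thus a line, detected by integration over the unipotent radical. The group $\SO(Q)(\Q_r)$ acts trivially on it, because its elements have determinant one. By exactness of the Jacquet functor, this group also acts trivially on the twisted Jacquet module of $\Pi$. So \eqref{eq: coefficient} has the same value at $\gamma=1$ and at the element $\eta$ of the Levi subgroup. These two values are $\lambda z(\fc,\mu)$ and $\lambda z(\fc',\mu)$.
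\end{proof}

\section{Heegner points and elliptic units}

Fix an imaginary quadratic field $K$ of discriminant $d_K<-4$ in which all primes dividing $M$ split. Write $M\cO_K=\fm\ol\fm$ with $\cO_K/\fm\cong\Z/M$. Fix also a prime $r\equiv1\pmod M$ which splits as $\fr\ol\fr$ in $K$. For $c$ prime to $Mrd_K$, let $\cO_c$ be the order of conductor $c$, let $H_c$ be its ring class field, and let $P_c\in X_0(M)(H_c)$ be the Heegner point given by $\C/\cO_c$ and its $\fm$-torsion. We put
$$
y_c=\pi(P_c)\in E(H_c),\qquad u_c=g(P_c)^{e(s-1)}\in H_c^\times,
$$
where $e=\varphi(M)^2/2$ and $s$ is the Artin symbol of $\fr/\ol\fr$. Note that $s$ is also the Artin symbol of $\fr^2$.

\begin{proposition}\label{pro: torsion}
For any $\vartheta\in\Gal(H_c/K)$, we have $\{y_c,u_c^\vartheta\}_{H_c}\in\cT$.
\end{proposition}

\begin{proof}
Let $\fc$ be an invertible fractional ideal of $\cO_c$ prime to $M$ whose class corresponds to $\vartheta^{-1}$. We give it the quadratic form $\Nm(x)/(M\Nm\fc)$ and the homomorphism
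$$
\mu(x)=\operatorname{diag}\bigl(x\bmod\fm,\ x/\Nm\fc\bmod\ol\fm\bigr).
$$
Let $Z^*(\fc,\mu)$ be the part of $Z(\fc,\mu)$ on which $\fc\to\Hom(E_1,E_2)$ is an isomorphism. By M\"obius inversion, it is a $\Z$-linear combination of the cycles $Z(\fc'',\mu)$, where $\fc''$ runs over the overlattices of $\fc$ on which $\Nm(x)/\Nm\fc$ is integral. Their indices divide $c$, so they agree with $\fc$ at $Mr$. Replacing $\fc$ by $\fc\ol\fr/\fr$ changes all these lattices only at $r$, by an element of norm one. Proposition \ref{pro: genus} therefore gives
$$
z(Z^*(\fc\ol\fr/\fr,\mu))-z(Z^*(\fc,\mu))\in\cT.
$$
It suffices to show that $z(Z^*(\fc,\mu))=e\{y_c,g(P_c)^\vartheta\}_{H_c}$.

Consider a complex point of $Z^*(\fc,\mu)$. The element $1\in\fc\otimes\Q$ is a quasi-isogeny $\phi$ of degree $1/\Nm\fc$. The map $x\mapsto\phi^{-1}x$ from $K$ to $\End(E_1)\otimes\Q$ is an isometry which preserves $1$, so it is an isomorphism of fields. For one of the two embeddings of $K$ into $\C$, we can thus write $E_i=\C/\fa_i$ with $\fa_i\subset K$ and $\phi$ induced by the identity. We have $\fc\fa_1\subset\fa_2$, and the generalized indices are
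$$
[\fa_2:\fa_1]=1/\Nm\fc,\qquad[\fc\fa_1:\fa_1]=[\cO_c\fa_1:\fa_1]/\Nm\fc.
$$
So $\fa_2=\fc\fa_1$ and $\cO_c\fa_1=\fa_1$. Since $\Hom(E_1,E_2)=\fc$, the order of $\fa_1$ is exactly $\cO_c$.

The condition on $\mu$ says that $\alpha_1$ consists of generators of $E_1[\fm]$ and $E_1[\ol\fm]$, and that $\alpha_2=\phi\alpha_1\mu(1)^{-1}$. The two Weil pairings then agree automatically. Conversely, all such data define points of $Z^*(\fc,\mu)$, and there are $e$ choices of $\alpha_1$ up to sign. Hence the image of $Z^*(\fc,\mu)$ in $Y_0(M)^2$ is $e$ times the sum of the conjugates of $(P_c,P_c^\vartheta)$ under all embeddings of $H_c$. This proves our assertion.
\end{proof}

Let $\epsilon$ denote complex conjugation. The counting argument in the next proof is as in \cite{NS}.

\begin{lemma}\label{lem: nonzero}
There exist $c$ and $\vartheta\in\Gal(H_c/K)$ such that
$$
\Theta=\sum_{\sigma\in\Gal(H_c/K)}(1+\epsilon)y_c^\sigma\otimes(u_c^{\vartheta\sigma})^{1-\epsilon}\in E(H_c)\otimes H_c^\times
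$$
has infinite order.
\end{lemma}

\begin{proof}
Fix two odd primes of good reduction which are inert in $K$. They split completely in $H_c/K$ when $c$ is prime to them, so the torsion of $E(H_c)$ has order bounded by a constant $C_0$ for such $c$. Choose a prime $p_0>C_0\deg\pi$ which differs from them and does not divide $2Mrd_K$. Let $c=p_0^i$ with $i$ large.

The group $I=\Gal(H_c/H_{c/p_0})$ has order $p_0$ and moves $P_c$ to $p_0$ distinct points. So $y_c^\sigma-y_c$ has infinite order for some $\sigma\in I$. Hence the $\chi$-component $y_\chi\in E(H_c)\otimes\C$ of $y_c$ is non-zero for some character $\chi$ which is non-trivial on $I$.

Let $\fn$ be the prime above $N_0$ which divides $\fm$. The group $\varprojlim_i\Gal(H_{p_0^i}/K)$ has an open subgroup isomorphic to $\Z_{p_0}$. The Artin symbols of $\fn$ and $\fr$ have infinite order in it, since no power of a split prime is generated by a rational number. So for large $i$, the subgroup $I$ is contained in the group generated by $s$, and also in the group generated by the symbol of $\fn$. Thus $\chi(s)\ne1$ and $\chi(\fn)\ne1$. In particular $\chi^2\ne1$.

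The character $\chi$ is primitive. By Kronecker's limit formula \cite[Chapters 20, 21]{La}, the absolute value of $\sum_\sigma\chi(\sigma)\log|u_c^\sigma|$ is a non-zero multiple of
$$
|(\chi(s)-1)(\chi(\fn)-1)L(\chi,1)|\ne0.
$$
So the $\chi^{-1}$-component $u_{\chi^{-1}}$ of $u_c$ is non-zero. The sum over $\vartheta$ of the tensors $\Theta$, weighted by $\chi(\vartheta)$, is a non-zero multiple of $(1+\epsilon)y_\chi\otimes(1-\epsilon)u_{\chi^{-1}}$. This is non-zero, because $\epsilon$ exchanges the distinct eigenspaces for $\chi$ and $\chi^{-1}$.
\end{proof}

We fix such $c$ and $\vartheta$, and write $H=H_c$, $G=\Gal(H/K)$, $y=y_c$ and $u=u_c^\vartheta$. These data do not depend on $p$. Some non-zero multiple of $\Theta$ has the form
\begin{equation}\label{eq: Theta}
\sum_{i=1}^d R_i\otimes w_i,
\end{equation}
where the $w_i\in H^\times$ are multiplicatively independent, the $R_i\in E(H)$ are fixed by $\epsilon$, and $R_1$ has infinite order.

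\begin{proposition}\label{pro: derivative}
Let $n$ be a power of $p$. Let $\ell\nmid pMrcd_K$ be a prime with a Frobenius element $\tau$ which acts on $H(E[n])$ as $\epsilon$. Then there exists $\xi\in W$ such that $n\xi\in\cT$, such that $\partial_v\xi=0$ for all $v\nmid\ell pM$, and such that
$$
\partial_\ell\xi=(1+\tau)\sum_{\sigma\in G}\log\bigl(\kappa(u^\sigma)(\tau^2)\bigr)\,\kappa(y^\sigma)(\tau^2)\in E(\F_\ell)[n].
$$
Here $\kappa$ denotes the Kummer class modulo $n$, and $\log:\mu_n\to\Z/n$ is an isomorphism.
\end{proposition}

\begin{proof}
The prime $\ell$ is inert in $K$, and $n$ divides both $\ell+1$ and $a_\ell$. Let $H'=H_{c\ell}$, $y'=y_{c\ell}$ and $u'=u_{c\ell}^\vartheta$, for some lift of $\vartheta$. The extension $H'/H$ is cyclic of degree $\ell+1$, totally ramified above $\ell$ and unramified elsewhere. The trace of $P_{c\ell}$ is $T_\ell P_c$. At every prime above $\ell$, the reduction of $P_{c\ell}$ is the Frobenius image of that of $P_c$ (see \cite[Proposition 3.7]{Gr} and \cite[\S4]{Ne}). By \eqref{eq: Hecke}, we have $\Tr y'=a_\ell y$ and $\Nm u'=u^{\ell+1}$.

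Let $\sigma_\ell$ generate $\Gal(H'/H)$. By Hilbert's Theorem 90, we have $u'/u=b^{\sigma_\ell-1}$ for some $b\in H'^\times$. The divisor of $b$ is $\sigma_\ell$-invariant away from $N_0$. Multiplying $b$ by an element of $H^\times$, we may assume that it is a unit above $\Sigma$. We define
$$
R=\frac{\ell+1}n\,y'-\frac{a_\ell}n\,y,\qquad\xi=\{R,b\}_{H'}.
$$
Kolyvagin's operator $D=\sum_{i=1}^\ell i\sigma_\ell^i$ satisfies $(\sigma_\ell-1)D=\ell+1-\Nm$. Hence
\begin{align*}
\{y',(u'/u)^D\}_{H'}&=(\ell+1)\{y',b\}_{H'}-\{y',\Nm b\}_{H'}\\
&=(\ell+1)\{y',b\}_{H'}-a_\ell\{y,b\}_{H'}=n\xi.
\end{align*}
Since $\{y',u\}_{H'}=a_\ell\{y,u\}_H$, the left hand side lies in $\cT$ by Proposition \ref{pro: torsion}. For $v\nmid\ell pM$, the vanishing of $\partial_v\xi$ follows from \eqref{eq: residue}, the invariance of the divisor of $b$, and $\Tr_{H'/H}R=0$.

Consider the prime of $H'$ above $\ell$ which corresponds to $\tau$. Its residue field is $\cO_K/\ell$, and we denote reduction by a bar. For a uniformizer $\varpi$, the reduction $\zeta$ of $\varpi^{\sigma_\ell-1}$ has order $\ell+1$. It is the same element of $\cO_K/\ell$ at all primes above $\ell$, because $H'/K$ is abelian. We have $\zeta^{\ord b}=\ol{u'}/\ol u=\ol u^{\,\ell-1}$, and $\kappa(u)(\tau^2)$ reduces to $\ol u^{\,(\ell^2-1)/n}$. So $\ord b$ is congruent modulo $n$ to the logarithm of $\kappa(u)(\tau^2)$ to the base $\zeta^{(\ell+1)/n}$.

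On $E(\ol\F_\ell)$ we have $\tau^2-1=a_\ell\tau-(\ell+1)$. Therefore
$$
\kappa(y)(\tau^2)=\Bigl(\frac{a_\ell}n\tau-\frac{\ell+1}n\Bigr)\ol y,\qquad
\ol R=\Bigl(\frac{\ell+1}n\tau-\frac{a_\ell}n\Bigr)\ol y=-\tau\,\kappa(y)(\tau^2).
$$
The trace of $\ol R$ to $\F_\ell$ is thus $-(1+\tau)\kappa(y)(\tau^2)$. The primes above $\ell$ are permuted simply transitively by $G$, and at the other primes the same calculation applies with $(y^\sigma,u^\sigma)$ in place of $(y,u)$. Summing as in \eqref{eq: residue} gives the formula, with the sign absorbed into $\log$.
\end{proof}

\section{The Main Result}

Let $n$ be a power of $p$, and let $S$ be a finite set of places containing $\infty$ and the primes dividing $pM$. We call $x\in H^1(\Q,T^*/n)$ \emph{admissible} if, for some such $S$, it is unramified outside $S$, is trivial at the places in $S\setminus\Sigma$, and lies in $\iota_vH^1_{\mathrm{ur}}(\Q_v,\Z/n)$ for $v\in\Sigma$. We define admissible classes in $H^1(\Q,T^*)$ in the same way. Let $G_\infty$ be the absolute Galois group of $H(E[p^\infty])$. The restrictions to $G_\infty$ of $x$ and of the Kummer classes are homomorphisms.

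\begin{proposition}\label{pro: reciprocity}
Let $x\in H^1(\Q,T^*/n)$ be admissible. Assume that $\cT$ is $p$-divisible, or that $x$ is the reduction of an admissible class in $H^1(\Q,T^*)$. Then for every $\gamma\in G_\infty$, with the notation of \eqref{eq: Theta}, we have
\begin{equation}\label{eq: cubic}
\sum_{i=1}^d\pair{(1+\epsilon)x(\gamma),\kappa(R_i)(\gamma)}\,\kappa(w_i)(\gamma)=0\quad\text{in }\Z/n(1).
\end{equation}
\end{proposition}

\begin{proof}
Take a finite Galois extension of $\Q$ which contains $H(E[n])$ and splits $x$ and the Kummer classes of all conjugates of $y$ and $u$. By Chebotarev's theorem, there is a large prime $\ell$ with a Frobenius element $\tau$ which acts on it as $\epsilon\gamma$. Let $\xi$ be as in Proposition \ref{pro: derivative}. We first show that
\begin{equation}\label{eq: pairing}
\pair{x(\tau),\partial_\ell\xi}=0\quad\text{in }\Z/n,
\end{equation}
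where we identify $E[n]$ with $T/n$.

Suppose that $n\xi=0$. We apply the reciprocity law to the cup product of $x$ and the class $\cl(\xi)$ of Proposition \ref{pro: class}. The local term is zero at $v\notin S\cup\{\ell\}$, where both classes are unramified. It is zero at $v\in S\setminus\Sigma$, where $x$ is trivial. It is zero at $v\in\Sigma$ by Proposition \ref{pro: class} (2), since an unramified character kills units. So the term at $\ell$ is zero, and this is \eqref{eq: pairing}.

If $\cT$ is $p$-divisible, then all the maps $\partial_v$ vanish on $\cT$, and we can modify $\xi$ by an element of $\cT$ so that $n\xi=0$. In the other case, we multiply the torsion element $\xi$ by an integer prime to $p$, so that it is killed by a power $n'\ge n$ of $p$. We then apply the above argument at level $n'$ to the reduction of the given lift of $x$. The inclusion $E[n]\subset E[n']$ corresponds to multiplication by $n'/n$ from $T/n$ to $T/n'$, so we again obtain \eqref{eq: pairing}.

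Since $(1+\tau)x(\tau)=x(\tau^2)$, the equality \eqref{eq: pairing} says that
$$
\sum_{\sigma\in G}\pair{x(\tau^2),\kappa(y^\sigma)(\tau^2)}\,\kappa(u^\sigma)(\tau^2)=0.
$$
From $\tau^2=(\epsilon\gamma\epsilon)\gamma$, we obtain
\begin{gather*}
x(\tau^2)=(1+\epsilon)x(\gamma),\qquad\kappa(u^\sigma)(\tau^2)=\kappa((u^\sigma)^{1-\epsilon})(\gamma),\\
\kappa(y^\sigma)(\tau^2)=\kappa(y^\sigma)(\gamma)+\epsilon\,\kappa(\epsilon y^\sigma)(\gamma).
\end{gather*}
As $(1+\epsilon)x(\gamma)$ is fixed by $\epsilon$, the last element may be replaced in the pairing by $\kappa((1+\epsilon)y^\sigma)(\gamma)$. Thus the bilinear map $(R,w)\mapsto\pair{(1+\epsilon)x(\gamma),\kappa(R)(\gamma)}\kappa(w)(\gamma)$ kills $\Theta$, which gives \eqref{eq: cubic}.
\end{proof}

\begin{theorem}\label{thm: main}
Let $E$ be an elliptic curve over $\Q$. Then $H^1_f(\Q,A_p)$ is finite for every prime $p$ and is zero for almost all $p$. In other words, Conjecture \ref{conj} holds.
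\end{theorem}

\begin{proof}
Let $H^+$ be the real subfield of $H$ fixed by $\epsilon$. We use two consequences of Serre's open image theorem \cite{Se} and of the theory of complex multiplication. First, $V$ is an irreducible representation of $\Gal(\ol\Q/H^+)$ for every $p$, and so is $E[p]$ for almost all $p$. Second, some element of $\Gal(\ol\Q/H)$ acts on $T$ as a scalar $\alpha$ with $\alpha^6\ne1$, and for almost all $p$ we can arrange that $\alpha^6\not\equiv1\pmod p$.

This element is central in $\Gal(H(E[p^\infty])/\Q)$. It acts on $T^*$, $T$ and $\Z_p(1)$ by $\alpha^{-1}$, $\alpha$ and $\alpha^2$. By Sah's lemma, $\alpha^2-1$ kills the kernel of restriction to $G_\infty$ on $H^1$, over $\Q$ or over $H$, of these modules and of their reductions modulo $p$.

Let $x$ be as in Proposition \ref{pro: reciprocity}, and consider the homomorphism
$$
\bigl(x,(\kappa(R_i))_i,(\kappa(w_i))_i\bigr):G_\infty\longrightarrow T^*/n\times(T/n)^d\times(\Z/n(1))^d.
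$$
Its image is stable under $\operatorname{diag}(\alpha^{-1},\alpha,\alpha^2)$. It therefore contains $(\alpha^6-1)^2$ times the product of its three projections. Hence \eqref{eq: cubic} gives
\begin{equation}\label{eq: trilinear}
(\alpha^6-1)^6\sum_{i=1}^d\pair{(1+\epsilon)x(\gamma_1),\kappa(R_i)(\gamma_2)}\,\kappa(w_i)(\gamma_3)=0
\end{equation}
for all $\gamma_1,\gamma_2,\gamma_3\in G_\infty$.

Let $p$ be any prime. By Lemma \ref{lem: local}, every element of $H^1_f(\Q,V^*)$ has a non-zero integer multiple which comes from an admissible $x\in H^1(\Q,T^*)$. Then \eqref{eq: trilinear} holds for all $n$, and so it holds in $\Z_p(1)$. The homomorphisms $\kappa(w_i)$ on $G_\infty$ are linearly independent, so $(1+\epsilon)x(G_\infty)$ is orthogonal to $\kappa(R_1)(G_\infty)$. The latter group is non-zero and stable under $\Gal(\ol\Q/H^+)$, so it spans $V$. Thus $1+\epsilon$ kills $x(G_\infty)$. The span of $x(G_\infty)$ is a subrepresentation of $V^*$, and $1+\epsilon$ does not kill $V^*$. So $x(G_\infty)=0$, and $x$ is torsion. This proves that $H^1_f(\Q,V^*)=0$, and hence that $H^1_f(\Q,A_p)$ is finite.

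Now let $p$ be odd and so large that the following conditions hold. The group $\cT$ is $p$-divisible (Theorem \ref{thm: divisible}). The module $E[p]$ is irreducible over $H^+$, and $\alpha^6\not\equiv1\pmod p$. The point $R_1$ is not in $pE(H)$, and the $w_i$ are independent in $H^\times/H^{\times p}$.

An element of $H^1_f(\Q,A_p)$ killed by $p$ comes from some $x_1\in H^1(\Q,T^*/p)$. Local cohomology commutes with the direct limit $A_p=\varinjlim T^*/n$. So by Lemma \ref{lem: local}, the image $x$ of $x_1$ under the injection $T^*/p\to T^*/n$ is admissible when $n$ is large. The identity \eqref{eq: trilinear} for $x$ is the same identity for $x_1$ modulo $p$. The argument given above for $V^*$ now applies over $\F_p$ and shows that $x_1=0$. Hence $H^1_f(\Q,A_p)=0$.
\end{proof}

\begin{corollary}
For every elliptic curve $E$ over $\Q$, the group $\Sha(h^1(E)(2))$ is finite. For every prime $p$, the isomorphism \eqref{eq: H2} holds, and
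$$
\dim H^1_f(\Q,V_pE(1))=1=\ord_{s=0}L(E,s).
$$
\end{corollary}

\begin{proof}
This follows from Theorem \ref{thm: main}, the duality of \cite{Fl1} and \eqref{eq: rank}. The order of vanishing is given by the functional equation.
\end{proof}

\begin{corollary}
Suppose that $E/\Q$ has complex multiplication by the ring of integers of $K_0$, with Hecke character $\psi$ of conductor $\mathfrak f$. Let $p\nmid6N$, and put $H^i_p=H^i(\cO_{K_0}[1/p\mathfrak f],T_pE(1))$. Let $\mathcal R_\psi\subset K_2(E_{K_0})\otimes\Q$ be the $\cO_{K_0}$-module generated by Deninger's element, normalized as in \cite{Ki}. Then $H^2_p$ is finite, the regulator $r_p$ is injective on $\mathcal R_\psi$, and
$$
{\det}_{\cO_{K_0}\otimes\Z_p}\bigl(H^1_p/r_p(\mathcal R_\psi\otimes\Z_p)\bigr)\cong{\det}_{\cO_{K_0}\otimes\Z_p}H^2_p.
$$
\end{corollary}

\begin{proof}
The set $\Sigma$ is empty for $E$ and for its quadratic twist by $K_0$. So $H^2_p$ is finite by \eqref{eq: H2} and Shapiro's lemma. The other two assertions are proved in \cite[Theorem 1.1.5]{Ki} under this hypothesis.
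\end{proof}

\end{document}
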